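\documentclass{amsart}
\usepackage{amssymb,amsfonts,amsmath}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{theorem}[thm]{Theorem}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\iso}{\cong}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Tw}{\mathit{Tw}}
\newcommand{\mhom}{\mathit{hom}}
\newcommand{\Hom}{\mathit{Hom}}
\newcommand{\HF}{\mathit{HF}}
\newcommand{\muhom}{\mu\mathit{hom}}
\newcommand{\eps}{\epsilon}

\begin{document}
\title[Milnor fibres]{Weighted intersections in Milnor fibres, \\ and a symplectic Torelli theorem}
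\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $f: (\C^{n+1},0) \rightarrow (\C,0)$ be a holomorphic germ with an isolated critical point, where $n \geq 3$. Its Milnor fibre $M_f$ is a Liouville domain of dimension $2n$, whose completion $\hat{M}_f$ depends only on $f$ up to symplectomorphism. As a smooth manifold, $M_f$ retains rather little of the singularity. The embedded topology of $f$ is governed by the Seifert form, which is defined through linking numbers in $S^{2n+1}$, and is lost when one forgets the ambient sphere. We will show that in the stable range, the symplectic structure remembers it.

\begin{theorem} \label{th:torelli}
Let $f$ and $g$ be isolated hypersurface singularities in $n+1 \geq 4$ variables, and suppose that the Hessian of $g$ has rank at least two. If $\hat{M}_f$ and $\hat{M}_g$ are symplectomorphic, the Seifert forms of $f$ and $g$ are isomorphic. Consequently, their links are isotopic in $S^{2n+1}$, and the two singularities have the same embedded topological type.
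\end{theorem}

The hypothesis says that $g = h(x) - y_1^2 - y_2^2$ is a double suspension, so it can be met in every stable equivalence class of singularities. Nothing is assumed about $f$, nor about the behaviour of the symplectomorphism at infinity. For a concrete case, let $h$ be an irreducible plane curve singularity with Milnor number $\mu$. Then $M_g$ is diffeomorphic to the connected sum of $\mu/2$ copies of $S^3 \times S^3$, with a ball removed. By the theorem, its symplectic structure determines the Alexander polynomial of $h$, and therefore all the Puiseux pairs.

Theorem \ref{th:torelli} is the extremal case of a result about symplectic embeddings. Set $\eps = (-1)^n$ and $\Lambda = \Z[q,q^{-1}]$. We write $a \mapsto \bar{a}$ for the involution $q \mapsto q^{-1}$, and $P^* = \bar{P}^t$ for matrices. Given a distinguished basis of oriented vanishing cycles $(V_1,\dots,V_\mu)$ for $f$, let $S_f$ be the upper triangular matrix with ones on the diagonal and entries $(-1)^{n(n+1)/2}\, V_i \cdot V_j$ for $i<j$. Up to a sign and a transposition, which depend only on $n$ and on conventions, this is the matrix of the Seifert form \cite{agv}. Put
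\begin{equation} \label{eq:q-form}
Q_f = S_f + \eps q\, S_f^t.
\end{equation}
Up to sign, $Q_f(1)$ is the intersection form.

\begin{theorem} \label{th:embedding}
Let $g$ be as in Theorem \ref{th:torelli}, and let $f_1,\dots,f_r$ be arbitrary isolated hypersurface singularities in the same number of variables. For any symplectic embedding $M_{f_1} \sqcup \cdots \sqcup M_{f_r} \hookrightarrow \hat{M}_g$, there is a matrix $P$ with entries in $\Lambda$ such that
\begin{equation}
P^* Q_g P = Q_{f_1} \oplus \cdots \oplus Q_{f_r},
\end{equation}
and such that $P(1)$ is the induced map on $H_n$.
\end{theorem}

For a complex number $\omega$ with $|\omega| = 1$, let $\mu_\pm(f,\omega)$ be the numbers of positive and negative eigenvalues of the Tristram-Levine form $(1-\bar\omega) S_f + (1-\omega) S_f^t$.

\begin{corollary} \label{th:semicontinuity}
In the situation of Theorem \ref{th:embedding}:
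\begin{itemize}
\item[(i)] $\sum_k \mu(f_k) \leq \mu(g)$. If equality holds, then $r = 1$, and $f_1$ has the same Seifert form and embedded topological type as $g$.
\item[(ii)] $\sum_k \mu_\pm(f_k,\omega) \leq \mu_\pm(g,\omega)$ for all $\omega$.
\end{itemize}
\end{corollary}

Adjacencies of singularities give rise to symplectic embeddings of Milnor fibres \cite{keating14}. For those particular embeddings, statements of this kind are classical. Part (i) corresponds to the L{\^e}-Ramanujam theorem \cite{le-ramanujam}. For suspensions of plane curves and generic $\alpha \in (0,1)$, the number $\mu_+(f,e^{2\pi i\alpha})$ counts the spectral numbers of the curve in $(\alpha,\alpha+1)$ \cite{borodzik-nemethi}, so that (ii) corresponds to Varchenko's semicontinuity of the spectrum \cite{varchenko}. Our embeddings need not come from any degeneration. As a further application, we determine the maximal number of disjoint Lagrangian spheres in the Milnor fibre of every isolated $cA$ threefold singularity (Corollary \ref{th:delta}).

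The proof has two parts. The first uses Seidel's description of the effect of suspension on Fukaya categories \cite{seidel-suspending}, in order to refine the intersection numbers of Lagrangian spheres in $\hat{M}_g$ to elements of $\Lambda$. Such $q$-intersection numbers were introduced in \cite{khovanov-seidel, seidel-solomon}, and their construction from $\C^*$-actions on directed categories is due to Seidel \cite{seidel-am, seidel-dilating}. Sections \ref{sec:weights} and \ref{sec:spheres} are a variant of that construction. It is tied to the presentation of $g$ as a suspension, and gives no direct information about the vanishing cycles of another singularity $f$. The second part, which is the main new step, supplies that information. The $q$-intersection numbers of those vanishing cycles define a local system on the complement of the discriminant of $f$. We show that such local systems are rigid (Proposition \ref{th:rigid}), which forces ours to be Givental's twisted monodromy representation \cite{givental}. The rigidity argument is a sheaf-theoretic form of a principle from microlocal analysis, namely that a simple holonomic system with smooth characteristic variety in generic position is essentially determined by its order \cite{kashiwara-kawai, pham}.

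Among earlier results which recover features of a singularity by symplectic means, the closest are McLean's. He obtained the minimal discrepancy from the contact structure on the link \cite{mclean16}, and the multiplicity and log canonical threshold from the link together with its contact embedding \cite{mclean19}. Links in particular weighted homogeneous families have been distinguished by explicit computation, for instance in \cite{ustilovsky, evans-lekili}. Restrictions on Lagrangian submanifolds of suspended Milnor fibres appear in \cite{seidel-am, seidel-disjoinable, seidel-dilating, li}. We do not know whether Theorem \ref{th:torelli} holds without the hypothesis on the Hessian.

\section{Algebraic weights\label{sec:weights}}

The ground field is $\C$. Let $\B$ be a strictly unital $A_\infty$-category with objects $V_1,\dots,V_m$ and finite-dimensional morphism spaces. Let $\A \subset \B$ be a subcategory with the same objects which is directed, meaning that $\mhom_\A(V_i,V_j)$ vanishes for $i>j$, and is spanned by the identity $e_i$ for $i = j$. Denote the Euler characteristic of $\mhom_\A(V_i,V_j)$ by $S_{ij}$. We make two assumptions:
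\begin{itemize} \itemsep.5em
\item the Euler characteristic of $\mhom_\B(V_i,V_j)$ is $S_{ij} - \eps S_{ji}$;
\item there is a strict $A_\infty$-functor $\rho: \B \rightarrow \A$ which is the identity on $\A$.
\end{itemize}
Writing $\PP = \ker(\rho)$, we then have $\B = \A \oplus \PP$ as $\A$-bimodules.

\begin{example} \label{th:suspension}
The algebraic suspension \cite[Section 2]{seidel-suspending} of a pair $\A_0 \subset \B_0$ has underlying space $\B = \A_0 \oplus \A_0 \oplus \B_0[-1]$, and $\A \iso \A_0$ consists of the triples $(a,a,0)$. The first two components of each $A_\infty$-operation on $\B$ are those of the two copies of $\A_0$. Hence, $\rho(a_+,a_-,b) = (a_-,a_-,0)$ satisfies our second assumption. The resulting splitting is that of \cite[Lemma 4.3]{seidel-suspending}.
\end{example}

Let $\TT_k$ be the directed $A_\infty$-category with objects $V_i^s$, for $1 \leq i \leq m$ and $1 \leq s \leq k$, morphism spaces
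\begin{equation}
\mhom_{\TT_k}(V_i^s,V_j^t) = \begin{cases}
\mhom_\B(V_i,V_j) & s<t, \\
\mhom_\A(V_i,V_j) & s = t, \\
0 & s>t,
\end{cases}
\end{equation}
and operations inherited from $\B$. Forgetting the upper index is a strict functor $\iota: \TT_k \rightarrow \B$. We will use $\kappa = \rho \circ \iota: \TT_2 \rightarrow \A$, as well as the induced functors on twisted complexes. Cohomology level morphism spaces are denoted by $\Hom^*$.

\begin{lemma} \label{th:orthogonal}
Let $X \in \Tw(\TT_3)$ satisfy $\Hom^*(V_j^3,X) = \Hom^*(X,V_j^3) = 0$ for all $j$. Then $X$ is quasi-isomorphic to an object of $\Tw(\TT_2)$, whose image under $\kappa$ is contractible.
\end{lemma}

\begin{proof}
The terms of $X$ involving the $V_j^3$ form a subcomplex $X'$, and by directedness $\Hom^*(V_j^3,X') = \Hom^*(V_j^3,X) = 0$. Hence $X'$ is contractible, and we may replace $X$ by $X/X' \in \Tw(\TT_2)$. After that, $\mhom(X,V_j^3) = \mhom_{\Tw(\B)}(\iota X,V_j)$. These complexes are acyclic for all $j$, so $\iota X$ is contractible, and so is $\rho(\iota X)$.
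\end{proof}

We now give $\TT_2$ an additional grading, called weight. The summand $\PP$ of $\mhom(V_i^1,V_j^2)$ has weight one, and the three copies of $\A$ have weight zero. A composable sequence of morphisms contains at most one which raises the upper index, so the $A_\infty$-operations preserve weight. The same is true of $\kappa$, if we put $\A$ in weight zero.

A {\em weighted twisted complex} is a twisted complex $X = (\bigoplus_{i,s} N_i^s \otimes V_i^s, \delta)$ over $\TT_2$, in which the finite-dimensional graded vector spaces $N_i^s$ carry weights as well, and $\delta$ has weight zero. For a vector space with degrees and weights, let $\chi_q \in \Lambda$ be the Euler characteristic in which weight $w$ is counted by $q^w$. The class of $X$ is the pair $(a,b) \in \Lambda^m \oplus \Lambda^m$, where $a_i = \chi_q(N_i^1)$ and $b_i = \chi_q(N_i^2)$. By our first assumption,
\begin{equation} \label{eq:euler}
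\chi_q \Hom^*(X,X') = \bar{a}^t S a' + \bar{a}^t (S - \eps q S^t) b' + \bar{b}^t S b'.
\end{equation}
If $a = -b$ and $a' = -b'$, this reduces to
\begin{equation} \label{eq:euler2}
\chi_q \Hom^*(X,X') = \bar{b}^t (S + \eps q S^t) b'.
\end{equation}

The next statement is an instance of a result from \cite{seidel-am}. In the directed case it has a short proof.

\begin{lemma} \label{th:equivariant}
Let $X \in \Tw(\TT_2)$ satisfy $\Hom^0(X,X) = \C$ and $\Hom^1(X,X) = 0$. Then $X$ is quasi-isomorphic to a weighted twisted complex, whose class is unique up to multiplication by a power of $q$.
\end{lemma}

\begin{proof}
Using the Yoneda embedding with reduced bar complexes, which are finite by directedness, we can replace $\TT_2$ by a directed dg category with finite-dimensional morphism spaces, compatibly with weights. We can also assume that the differential $\delta$ of $X$ involves no identity morphisms. Let $\EE$ be the endomorphism dg algebra of $\bigoplus N_i^s \otimes V_i^s$, and $\EE_+$ the nilpotent ideal spanned by morphisms between different $V_i^s$. Then $\delta$ is a point of the affine scheme $Z \subset \EE^1_+$ of Maurer-Cartan elements. The group $G$ of invertible elements of $\EE^0$ acts on $Z$ by gauge transformations, and the weights on $\TT_2$ extend this to an action of $G \rtimes \C^*$.

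The Zariski tangent space to $Z$ at $\delta$ consists of degree one cocycles in $\mhom(X,X)$, while the tangent space to $G\delta$ consists of all degree one coboundaries. Hence $G\delta$ is open in $Z$. It follows that the stabilizer of $\delta$ in $G \rtimes \C^*$ surjects onto $\C^*$. The kernel of that surjection is the group of units in the algebra of degree zero cocycles, which is connected. By passing to a maximal torus, one therefore finds a section. After conjugating by an element of the unipotent radical $1 + \EE_+^0$, the section takes values in the Levi subgroup $\prod_{i,s} \mathrm{Aut}(N_i^s) \times \C^*$. It then defines weights on the $N_i^s$, for which the conjugated differential has weight zero.

If $X$ and $X'$ are two weighted models of the same object, $\Hom^0(X,X')$ is one-dimensional. Its generator is a quasi-isomorphism of pure weight, which proves uniqueness.
\end{proof}

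Let $C_i = \mathit{Cone}(e_i: V_i^1 \rightarrow V_i^2)$. This is a weighted twisted complex, for which $b = -a$ is the $i$-th unit vector.

\begin{lemma} \label{th:generation}
Let $X$ be a weighted twisted complex such that $\kappa X$ is contractible. Then its class satisfies $a = -b$, and $X$ lies in the triangulated subcategory generated by $C_1,\dots,C_m$.
\end{lemma}

\begin{proof}
Filter $X$ by the weights of the spaces $N_i^s$. The components of $\delta$ which lie in $\PP$ lower that weight by one, and the others preserve it. The graded pieces $X_w$ are therefore twisted complexes over the weight zero part of $\TT_2$, and $\kappa X = \bigoplus_w \kappa X_w$. Each $X_w$ has the form $\mathit{Cone}(u: Y^1 \rightarrow Z^2)$, where $u: Y \rightarrow Z$ is a closed morphism in $\Tw(\A)$, and the superscripts indicate the two copies of $\A$. Since $\kappa X_w = \mathit{Cone}(u)$ is contractible, $u$ is a quasi-isomorphism. Hence $Y$ and $Z$ have the same class in $K_0(\A) = \Z^m$, which proves that $a = -b$. Moreover, $X_w$ is quasi-isomorphic to $\mathit{Cone}(\mathrm{id}: Y^1 \rightarrow Y^2)$, and that is an iterated extension of shifts of the $C_i$.
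\end{proof}

\section{Sesquilinear forms\label{sec:forms}}

By a {\em $q$-form} we mean a square matrix $\Gamma$ over $\Lambda$ with $\Gamma = \eps q\, \Gamma^*$. An example is \eqref{eq:q-form}. The associated pairing $\langle x,y \rangle = \bar{x}^t \Gamma y$ satisfies $\langle y,x \rangle = \eps q\, \overline{\langle x,y \rangle}$. Call $v$ a {\em root} if $\langle v,v \rangle = 1 + \eps q$. For a root, define
\begin{equation} \label{eq:reflection}
T_v(x) = x - \langle v,x \rangle v, \qquad T_v^{-1}(x) = x - \eps q^{-1} \langle v,x \rangle v.
\end{equation}
Direct computation shows that $T_v$ is an isometry, and that $T_v(v) = -\eps q\, v$. It does not change if $v$ is multiplied by a unit $\pm q^k$ of $\Lambda$. Moreover, $A T_v A^{-1} = T_{Av}$ for any isometry $A$.

\begin{lemma} \label{th:braid}
Let $v,w$ be roots. If $\langle v,w \rangle = 0$, then $T_v T_w = T_w T_v$. If $\langle v,w \rangle$ is a unit, then $T_v T_w T_v = T_w T_v T_w$.
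\end{lemma}

\begin{proof}
In the first case, $T_v(w) = w$. In the second case, with $u = \langle v,w \rangle$, we have $u\bar{u} = 1$ and hence $T_v T_w(v) = T_v(v - \eps q \bar{u}\, w) = -\eps q \bar{u}\, w$. So $T_vT_w$ conjugates $T_v$ to $T_w$.
\end{proof}

The following observation is familiar from knot theory, and the proof uses a version of Trotter's trace \cite{trotter}.

\begin{lemma} \label{th:trotter}
Let $S,S' \in \mathit{GL}_m(\Z)$, and set $Q = S + \eps q S^t$, $Q' = S' + \eps q (S')^t$. If $Q' = P^* Q P$ for some matrix $P$ over $\Lambda$, then $S$ and $S'$ are congruent over $\Z$.
\end{lemma}

\begin{proof}
Both $\det(Q)$ and $\det(Q')$ are polynomials of degree $m$, with leading and constant coefficients $\pm 1$. The difference between the highest and lowest exponent of a Laurent polynomial is additive under multiplication. It follows that $\det(P)$ is a monomial, and then that it is a unit. So $P$ is invertible.

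Since $S$ is unimodular, the inclusion of constant vectors is an isomorphism of abelian groups from $\Z^m$ to $H = \Lambda^m/Q\Lambda^m$. The formula $(x,y) \mapsto \bar{x}^t Q^{-1} y$ defines a pairing $H \times H \rightarrow \Q(q)/\Lambda$. Compose it with the additive map $\Q(q)/\Lambda \rightarrow \Q$ which takes the constant term of the Laurent expansion at $q = 0$, and subtracts the constant term of the expansion at $q = \infty$. The matrix $Q^{-1}$ equals $S^{-1}$ at $q = 0$ and vanishes at $q = \infty$, so the outcome is the bilinear form $S^{-1}$ on $\Z^m$. Now $y \mapsto P^*y$ induces an isomorphism $\Lambda^m/Q\Lambda^m \rightarrow \Lambda^m/Q'\Lambda^m$ which preserves the pairings. Hence $S^{-1}$ and $(S')^{-1}$ are congruent, and so are their inverses.
\end{proof}

\section{Discriminants\label{sec:discriminants}}

Let $f$ be any isolated hypersurface singularity, with Milnor number $\mu$. Take a versal unfolding
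\begin{equation}
f_b(x) = f(x) + \textstyle\sum_k b_k \phi_k(x),
\end{equation}
where the $\phi_k$ vanish at the origin, span the maximal ideal of the Jacobian algebra, and include the coordinate functions on $\C^{n+1}$. As usual, $x$ is restricted to a Milnor ball, the values $t$ to a small disc $D$, and the parameters $b$ to a much smaller ball $B$. Set $U = B \times D$, with projection $\pi: U \rightarrow B$. The discriminant $\Delta \subset U$ is the set of those $(b,t)$ for which $t$ is a critical value of $f_b$. It is a hypersurface, finite of degree $\mu$ over $B$, and it meets $\{0\} \times D$ only at the origin. We refer to \cite{agv} for the classical theory, and to \cite{seidel-book, keating15} for its symplectic version.

We first recall the structure of $\pi_1(U \setminus \Delta)$. Let $\Xi \subset B$ be the bifurcation hypersurface, over which there are fewer than $\mu$ critical values. Fix $b \notin \Xi$, and let $\Phi$ be the fundamental group of $(\{b\} \times D) \setminus \Delta$, with base point near $\partial D$. A distinguished basis of vanishing paths gives free generators $(x_1,\dots,x_\mu)$ of $\Phi$, which we call a {\em distinguished system}. Any two such systems are related by Hurwitz moves $(x_i,x_{i+1}) \mapsto (x_i x_{i+1} x_i^{-1},x_i)$ and their inverses. Our conventions are such that $\Phi$ acts on the left on isotopy classes of Lagrangian spheres in $\hat{M}_f$, with $x_i$ acting by the Dehn twist along the $i$-th vanishing cycle $V_i$. The vanishing cycle belonging to $x = w x_i w^{-1}$ is $V_x = w(V_i)$.

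Over $B \setminus \Xi$, the complement of $\Delta$ is a fibre bundle, with a section given by the base point. Putting $\Xi \times D$ back kills the meridians of $\Xi$ in that section, and those generate $\pi_1(B \setminus \Xi)$. This is the Zariski-van Kampen argument. It shows that $\pi_1(U \setminus \Delta)$ is the quotient of $\Phi$ by the relations $\beta(w) = w$, where $\beta$ runs over the braid monodromies of meridians of $\Xi$. By versality, at a generic point of $\Xi$ either two nondegenerate critical points have the same value, or there is a critical point of type $(A_2)$. Correspondingly, $\beta$ is the square or the cube of a half-twist. The vanishing cycles of two distinct critical points in one fibre are disjoint, and those of an $(A_2)$ singularity meet once. To summarize:

\begin{lemma} \label{th:presentation}
$\pi_1(U \setminus \Delta)$ is the quotient of $\Phi$ by relations of the form $xy = yx$ and $xyx = yxy$, where in each case $x$ and $y$ are consecutive members of some distinguished system. Up to Lagrangian isotopy, $V_x$ and $V_y$ are disjoint for a relation of the first kind, and intersect transversally in one point for a relation of the second kind. \qed
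\end{lemma}

The other property of $\Delta$ that we need concerns its conormal variety. The critical set $\Sigma = \{(x,b) \,:\, d_xf_b = 0\}$ is smooth, because the unfolding contains all linear functions. It is connected, because it is finite over $B$ with a single point over the origin. Consider the map
\begin{equation} \label{eq:conormal}
\begin{aligned}
& \Sigma \times \C^* \longrightarrow \dot{T}^*U = T^*U \setminus \{\text{zero-section}\}, \\
& (x,b,\tau) \longmapsto \big(b,f_b(x);\, \tau(dt - \textstyle\sum_k \phi_k(x)\, db_k)\big).
\end{aligned}
\end{equation}
It is proper, and it is an embedding, since $x$ can be read off from the covector. Its image $\mathbb{L}$, which is the conormal variety of $\Delta$ minus the zero-section, is therefore a connected {\em smooth} Lagrangian submanifold. Every covector in $\mathbb{L}$ has nonzero $dt$-component, and the fibre of $\mathbb{L}$ over the origin is $\C^* dt$.

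Take $\lambda \in \C^* \setminus \{1\}$. A local system $\LL$ of complex vector spaces on $U \setminus \Delta$ is {\em of type $\lambda$} if it has rank $\mu$, has no nonzero global sections, and if its monodromy around a smooth point of $\Delta$ is conjugate to $\mathrm{diag}(\lambda,1,\dots,1)$. Each member of a distinguished system then fixes a hyperplane. Since the system generates $\pi_1(U \setminus \Delta)$, these $\mu$ hyperplanes have zero intersection, which means that they are independent. Write $j$ for the inclusion of $U \setminus \Delta$, and let $\FF = j_*\LL$ be the ordinary (not derived) direct image. This is a $\C$-constructible sheaf. Our reference for microlocal sheaf theory is \cite{ks}.

\begin{lemma} \label{th:microsupport}
If $\LL$ is of type $\lambda$, the stalk of $\FF$ at the origin vanishes, and the microsupport of $\FF$ is contained in the union of $\mathbb{L}$ and the zero-section.
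\end{lemma}

\begin{proof}
Take $z \in \Delta$, and let $k(z)$ be the local degree of $\Delta \rightarrow B$ at that point. Consider neighbourhoods $B' \times D'$ of $z$, where $D'$ is a disc whose closure contains no other critical value of $f_{\pi(z)}$, and $B'$ is a ball which is so small that $\Delta$ avoids $B' \times \partial D'$.

{\bf Step 1.} {\em $\dim \FF_z = \mu - k(z)$.}

By the Zariski-van Kampen argument, $\pi_1((B' \times D') \setminus \Delta)$ is generated by $k(z)$ meridians in a generic vertical disc. These are part of a distinguished system. The space of sections of $\FF$ over $B' \times D'$ is therefore an intersection of $k(z)$ independent hyperplanes. This holds for all such neighbourhoods, which proves the claim. At the origin $k = \mu$, so the stalk there vanishes.

{\bf Step 2.} {\em $R\pi_*(\FF|B' \times D')$ is a constant sheaf on $B'$.}

We may replace $D'$ by its closure, and use proper base change. Take any $b \in B'$, and let $z_1,\dots,z_s$ be the points of $\Delta$ in $\{b\} \times D'$. Join them to a base point $*$ by disjoint paths. The cohomology of $\FF$ on $\{b\} \times D'$ is then that of the two-term complex
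\begin{equation} \label{eq:two-term}
\LL_* \longrightarrow \textstyle\bigoplus_i \LL_*/\FF_{z_i}.
\end{equation}
By Step 1, $\FF_{z_i}$ is an intersection of $k(z_i)$ hyperplanes. Moving $b$ to a nearby generic point, one sees that all $k(z) = \sum_i k(z_i)$ of these hyperplanes belong to a single distinguished system, hence are independent. So \eqref{eq:two-term} is onto, with kernel of dimension $\mu - k(z)$. That kernel contains the sections of $\FF$ over $B' \times D'$, and by dimension it is equal to them.

{\bf Step 3.} {\em The microsupport has no other components.}

The microsupport is a union of conormal varieties $T^*_ZU$ of irreducible analytic subsets \cite[Theorem 8.5.5]{ks}, and apart from $Z = U$, these subsets lie in $\Delta$. Suppose that some $Z$ of codimension $\geq 2$ in $U$ occurs, and choose one of maximal dimension. Let $z$ be a generic point of $Z$. Near that point, $\pi$ maps $Z$ isomorphically to a submanifold of positive codimension in $B$. Hence there is a holomorphic function $\psi$ near $\pi(z)$, vanishing at that point and with $d\psi \neq 0$, such that $(\psi \circ \pi)|Z$ has a nondegenerate critical point at $z$. The covector $d(\psi \circ \pi)_z$ lies in $T^*_ZU$. It does not lie in $\mathbb{L}$, since it has no $dt$-component, and by our choice of $Z$ and $z$, it lies in no other component of the microsupport. By \cite[Propositions 6.6.1 and 7.5.3]{ks}, it follows that
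\begin{equation}
\big(R\Gamma_{\{\mathrm{re}(\psi \circ \pi) \geq 0\}} \FF \big)_z \neq 0.
\end{equation}
On the other hand, this stalk is the direct limit, as $D'$ shrinks, of the stalks at $\pi(z)$ of $R\Gamma_{\{\mathrm{re}(\psi) \geq 0\}} R\pi_*(\FF|B' \times D')$. Those vanish by Step 2, because $d\psi \neq 0$. This is a contradiction.
\end{proof}

\begin{proposition} \label{th:rigid}
Between any two local systems $\LL_1,\LL_2$ of type $\lambda$, there is a nonzero homomorphism $\LL_1 \rightarrow \LL_2$.
\end{proposition}

\begin{proof}
Let $\FF_i = j_*\LL_i$, and let $\mathcal{M}$ be the restriction of $\muhom(\FF_1,\FF_2)$ to $\dot{T}^*U$. By Lemma \ref{th:microsupport}, it is supported on $\mathbb{L}$. Since $\mathbb{L}$ is a smooth Lagrangian submanifold, $\mathcal{M}$ is locally constant along it \cite[Corollary 6.4.3]{ks}.

Near a generic point of $\Delta$, both $\FF_1$ and $\FF_2$ are isomorphic to the direct sum of a constant sheaf and $j_!\mathcal{K}$, where $\mathcal{K}$ is the rank one local system with monodromy $\lambda$. The sheaf $j_!\mathcal{K}$ has microlocal rank one along the conormal bundle of $\Delta$. Over such a neighbourhood, $\mathcal{M} \iso \muhom(j_!\mathcal{K},j_!\mathcal{K})$ is therefore the constant sheaf on $\mathbb{L}$, generated by the identity. Because $\mathbb{L} \iso \Sigma \times \C^*$ and $\Sigma$ is connected, it follows that $\mathcal{M}$ is a rank one local system in degree zero, whose monodromy around every fibre $\C^*$ is trivial. In particular, $H^0(\C^* dt; \mathcal{M}) = \C$ for the fibre over the origin.

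Now use Sato's triangle \cite[Section 4.4]{ks},
\begin{equation}
R\mathcal{H}\mathit{om}(\FF_1,\C_U) \otimes \FF_2 \longrightarrow R\mathcal{H}\mathit{om}(\FF_1,\FF_2) \longrightarrow R\dot{p}_*\mathcal{M} \xrightarrow{+1}
\end{equation}
where $\dot{p}: \dot{T}^*U \rightarrow U$ is the projection. The first term has zero stalk at the origin, since that is true of $\FF_2$. Hence $\mathcal{H}\mathit{om}(\FF_1,\FF_2)_0 \iso H^0(\C^* dt;\mathcal{M}) = \C$. A generator of this stalk gives a nonzero homomorphism $\LL_1 \rightarrow \LL_2$ near the origin. It extends to all of $U \setminus \Delta$, because a distinguished system of loops can be found in any neighbourhood of the origin.
\end{proof}

\section{Lagrangian spheres\label{sec:spheres}}

Let $g = h(x) - y_1^2 - y_2^2$ be as in Theorem \ref{th:torelli}, with Milnor number $m$, and set $g' = h(x) - y_1^2$. A Morsification of $h$, together with a distinguished basis of vanishing paths, determines vanishing cycles $(V_1,\dots,V_m)$ in $M_{g'}$ and $(W_1,\dots,W_m)$ in $M_g$. Let $\B$ be a strictly unital model for the full subcategory of the Fukaya category of $M_{g'}$ with objects $V_i$, and $\A$ its directed subcategory. For $k = 2,3$, let $E_k$ be the total space of the exact Lefschetz fibration over a disc whose fibre is $M_{g'}$, and whose vanishing cycles are $k$ consecutive copies of $(V_1,\dots,V_m)$. Its directed category is $\TT_k$. We need the following known results.
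\begin{itemize} \itemsep.5em
\item[(a)] The pair $(\A,\B)$ is quasi-isomorphic to the algebraic suspension of the corresponding pair for $h$ \cite[Theorem 6.4]{seidel-suspending}. (That theorem is formulated for polynomials with a Palais-Smale property. To apply it to a germ, represent $h$ by a polynomial with leading part $\sum x_i^d$, $d \gg 0$. The local vanishing cycles are then part of a global distinguished basis, and algebraic suspension commutes with passing to a subset of the objects.)

\item[(b)] Projection to $y_2$ identifies $\hat{M}_g$ with the completion of $E_2$, in such a way that $W_i$ becomes the matching cycle joining the two copies of $V_i$. See \cite[Section 18]{seidel-book} and \cite[Section 6]{seidel-suspending}.

\item[(c)] The closed exact graded {\em Spin} Lagrangian submanifolds of $E_3$, together with the Lefschetz thimbles, are objects of an $A_\infty$-category, in which morphisms from or to a closed submanifold are given by Floer cohomology. This category admits a cohomologically full and faithful embedding into $\Tw(\TT_3)$. The embedding takes the thimbles of our basis to the objects $V_i^s$, and the suitably graded matching cycles $W_i$ to the cones $C_i$ \cite[Theorem 18.24 and Proposition 18.21]{seidel-book}.

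\item[(d)] For a framed Lagrangian sphere $L$, the Dehn twist $\tau_L(L')$ is quasi-isomorphic to the cone of the evaluation map $\HF^*(L,L') \otimes L \rightarrow L'$ \cite[Corollary 17.17]{seidel-book}.
\end{itemize}
Poincar{\'e} duality for Floer cohomology in $M_{g'}$, which has dimension $2(n-1)$, gives the first assumption of Section \ref{sec:weights}. By (a) and Example \ref{th:suspension}, we may suppose that the second one holds as well. By (c) and \eqref{eq:euler2}, the Euler characteristic of $\HF^*(W_i,W_j)$ is $S_{ij}$ for $i<j$. So if we orient the $W_i$ by their gradings, the matrix $S$ of Section \ref{sec:weights} is $S_g$. We equip $\Lambda^m$ with the $q$-form $Q_g$, and use the $W_i$ to identify $H_n(M_g) = \Z^m$.

\begin{proposition} \label{th:classes}
To every Lagrangian sphere $L \subset \hat{M}_g$ one can associate a vector $v(L) \in \Lambda^m$, which up to units depends only on the Lagrangian isotopy class of $L$, such that the following holds.
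\begin{itemize}
\item[(i)] At $q = 1$, $v(L)$ specializes to $\pm [L]$.
\item[(ii)] $v(L)$ is a root.
\item[(iii)] $\langle v(L),v(L') \rangle$ is zero if $L \cap L' = \emptyset$, and is a unit if $L$ and $L'$ intersect transversally in one point.
\item[(iv)] $v(\tau_L^{\pm 1}(L')) = T_{v(L)}^{\pm 1}\, v(L')$, up to units.
\end{itemize}
\end{proposition}

\begin{proof}
Think of $E_2$ as the part of $E_3$ lying over a subdisc which contains the first $2m$ critical values, and avoids the last $m$ vanishing paths. By (b), the backwards Liouville flow moves $L$ into $E_2$. Since $L$ is simply connected, it is exact and can be graded, and Lagrangian isotopies do not affect its quasi-isomorphism class up to shift. It is disjoint from the last $m$ thimbles, so Lemma \ref{th:orthogonal} applies to its image in $\Tw(\TT_3)$. Because $\HF^*(L,L) \iso H^*(S^n;\C)$, Lemma \ref{th:equivariant} provides a weighted model $X_L$ for that image. By Lemma \ref{th:generation}, its class has the form $(-b,b)$, and we set $v(L) = b$. Then \eqref{eq:euler2} says that
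\begin{equation} \label{eq:q-floer}
\langle v(L),v(L') \rangle = \chi_q \HF^*(L,L'),
\end{equation}
which implies (iii). The evaluation map in (d) has weight zero, so its cone is a weighted model for $\tau_L(L')$. This proves (iv) for $\tau_L$, and the statement for $\tau_L^{-1}$ follows. Next, the Euler characteristic of $\Hom^*(V_i^2,X_L)$ is the $i$-th component of $S\,b(1)$. Up to a sign which is independent of $L$, it is also the intersection number of $L$ with a thimble. So $b(1)$ is a linear function of $[L]$. That function takes $[W_i]$ to the $i$-th unit vector, which proves (i).

It remains to show that the weight $w(L)$ of $\HF^n(L,L)$ is one. For the $W_i$ this holds by \eqref{eq:q-floer}, since the diagonal entries of $Q_g$ are $1 + \eps q$. For any two spheres, the products
\begin{equation}
\begin{aligned}
& \HF^{n-*}(L',L) \otimes \HF^*(L,L') \longrightarrow \HF^n(L,L), \\
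& \HF^*(L,L') \otimes \HF^{n-*}(L',L) \longrightarrow \HF^n(L',L')
\end{aligned}
\end{equation}
are nondegenerate \cite[Section 12e]{seidel-book} and preserve weight. If $\HF^*(L,L') \neq 0$, both $w(L)$ and $w(L')$ are therefore equal to the sum of the highest weight in $\HF^*(L,L')$ and the lowest weight in $\HF^*(L',L)$. Finally, Lemma \ref{th:generation} says that $X_L$ is generated by the $C_i$. Since $X_L$ is nonzero, it follows that $\HF^*(L,W_i) \neq 0$ for some $i$. Hence $w(L) = w(W_i) = 1$.
\end{proof}

\begin{remark}
The application of Lemmas \ref{th:orthogonal}--\ref{th:generation} used only that $H^1(L;\C) = 0$. Hence, every closed connected exact graded Spin Lagrangian submanifold of $\hat{M}_g$ with that property lies in the triangulated subcategory generated by the vanishing cycles. By \cite[Corollary 6.5]{seidel-suspending}, this subcategory is the derived category of the trivial extension $\A \oplus \A^\vee[-n]$.
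\end{remark}

\section{Embeddings of Milnor fibres\label{sec:proofs}}

Let $f$ be as in Section \ref{sec:discriminants}, with a distinguished system $(x_1,\dots,x_\mu)$. From now on, $V_1,\dots,V_\mu$ denote its oriented vanishing cycles. Suppose that $\Gamma$ is a $q$-form on $\Lambda^\mu$ for which the unit vectors $\mathbf{e}_i$ are roots. Then $x_i \mapsto T_{\mathbf{e}_i}$ defines a representation $R_\Gamma$ of the free group $\Phi$ on $\Lambda^\mu$. An element $x = w x_i w^{-1}$ acts by $T_{\mathbf{e}_x}$, where $\mathbf{e}_x = R_\Gamma(w)\mathbf{e}_i$. By Lemma \ref{th:braid}, the representation descends to $\pi_1(U \setminus \Delta)$ provided that:
\begin{equation} \label{eq:criterion}
\parbox{30em}{$\langle \mathbf{e}_x,\mathbf{e}_y \rangle$ is zero for every relation of the first kind in Lemma \ref{th:presentation}, and is a unit for every relation of the second kind.}
\end{equation}
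The basic example is Givental's \cite{givental}.

\begin{lemma} \label{th:givental}
$\Gamma = Q_f$ satisfies \eqref{eq:criterion}.
\end{lemma}

\begin{proof}
Write $s(u,v) = u^t S_f v$ for $u,v \in H_n(M_f) = \Z^\mu \subset \Lambda^\mu$, so that $\langle u,v \rangle = s(u,v) + \eps q\, s(v,u)$. Suppose that $u$ and $v$ are the classes of consecutive vanishing cycles in any distinguished basis. Then $s(v,u) = 0$, and $s(u,v) = \pm u \cdot v$. By \eqref{eq:reflection},
\begin{equation}
T_u(v) = v - s(u,v) u, \qquad T_v^{-1}(u) = u - s(u,v) v.
\end{equation}
These expressions are independent of $q$, and agree with the classical Picard-Lefschetz formulae. By induction on the number of Hurwitz moves, $\mathbf{e}_x$ is therefore equal to $[V_x]$ up to a unit, for every member $x$ of a distinguished system. For consecutive members, it follows that $\langle \mathbf{e}_x,\mathbf{e}_y \rangle$ is a unit times $V_x \cdot V_y$.
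\end{proof}

\begin{proof}[Proof of Theorem \ref{th:embedding}]
Consider first a single embedding $M_f \hookrightarrow \hat{M}_g$. Any Lagrangian sphere or Lagrangian isotopy in $\hat{M}_f$ can be moved into $M_f$ by the Liouville flow, so that $v(L)$ makes sense for $L \subset \hat{M}_f$. Choose representatives $v_i = v(V_i)$, with signs such that $v_i(1)$ is the image of $[V_i]$. Let $P_0: \Lambda^\mu \rightarrow \Lambda^m$ be the matrix with columns $v_i$, and set
\begin{equation}
\Gamma = P_0^* Q_g P_0.
\end{equation}
This is a $q$-form for which the $\mathbf{e}_i$ are roots. Since the embedding preserves intersection numbers, $\Gamma(1) = Q_f(1)$.

By construction, $P_0$ intertwines $T_{\mathbf{e}_i}$ with $T_{v_i}$. Applying Proposition \ref{th:classes}(iv) repeatedly, one finds that $P_0\mathbf{e}_x = v(V_x)$ up to a unit, for every $x = wx_iw^{-1}$. Hence $\langle \mathbf{e}_x,\mathbf{e}_y \rangle$ is a unit times $\langle v(V_x),v(V_y) \rangle$. By Lemma \ref{th:presentation} and Proposition \ref{th:classes}(iii), $\Gamma$ satisfies \eqref{eq:criterion}.

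Now embed $\Lambda$ into $\C$ by sending $q$ to a transcendental number. Then $R_\Gamma$ and $R_{Q_f}$ become representations of $\pi_1(U \setminus \Delta)$ on $\C^\mu$. In either one, the image of $x_i - 1$ is the line $\C\mathbf{e}_i$, on which $x_i$ acts by $-\eps q \neq 1$. These lines span $\C^\mu$, so the dual representations have no invariant vectors. They are therefore local systems of type $\lambda = -\eps q^{-1}$. Proposition \ref{th:rigid}, after dualizing back, yields a nonzero intertwiner $\Psi$ from $R_\Gamma$ to $R_{Q_f}$. It must preserve the eigenlines, so $\Psi \mathbf{e}_i = d_i \mathbf{e}_i$ for some $d_i \in \C$. Comparing the two actions of $x_i$ on $\mathbf{e}_j$, we get
\begin{equation} \label{eq:intertwine}
d_i\, \Gamma_{ij} = (Q_f)_{ij}\, d_j \quad \text{for all $i,j$.}
\end{equation}

Recall that the Dynkin diagram of $f$, in which $i \neq j$ are joined if $(Q_f)_{ij} \neq 0$, is connected \cite[Section 3]{agv}. If $d_i = 0$, then \eqref{eq:intertwine} shows that $d_j = 0$ for all neighbours $j$ of $i$. Since $\Psi \neq 0$, no $d_i$ can vanish. Take an edge of the diagram with endpoints $i<j$, and write $c = (S_f)_{ij} \neq 0$. Multiplying the equations \eqref{eq:intertwine} for $(i,j)$ and $(j,i)$ gives $\Gamma_{ij}\Gamma_{ji} = \eps q c^2$, or equivalently
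\begin{equation}
\Gamma_{ij}\, \overline{\Gamma_{ij}} = c^2 \in \Lambda.
\end{equation}
It follows that $\Gamma_{ij}$ is a monomial. Because $\Gamma_{ij}(1) = c$, it equals $c\, q^k$ for some $k$, and then $d_j = q^k d_i$. Using connectedness again, we can rescale $\Psi$ so that every $d_i$ is a power of $q$. At that point $\Psi$ is a diagonal matrix over $\Lambda$, with $\Psi^* = \Psi^{-1}$ and $\Psi(1) = \mathrm{id}$, and \eqref{eq:intertwine} reads $\Gamma = \Psi^* Q_f \Psi$. So $P = P_0\Psi^{-1}$ has the required properties.

If there are several components $M_{f_k}$, apply this argument to each of them. The columns of $P$ are vectors $v(L)$, and those which come from different components are orthogonal by Proposition \ref{th:classes}(iii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{th:semicontinuity}]
The matrices $Q_{f_k}$ have nonzero determinant. Hence $P$ is injective, which gives the inequality in (i). In the case of equality, Lemma \ref{th:trotter} shows that $S_g$ is congruent over $\Z$ to $S_{f_1} \oplus \cdots \oplus S_{f_r}$. The Seifert form determines the monodromy, whose trace is $(-1)^{n+1}$ for every singularity \cite{acampo}. So $r = 1$, and the two Seifert forms are isomorphic. For $n \geq 3$, the Seifert form determines the isotopy class of the link in $S^{2n+1}$ \cite{durfee, kato}, and the germ of the pair $(\C^{n+1},f^{-1}(0))$ is homeomorphic to the cone over the sphere with that link.

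For (ii), substitute $q = -\eps\omega$. The involution on $\Lambda$ becomes complex conjugation, and $(1-\bar\omega) Q_f$ becomes the Tristram-Levine form. Pulling back a hermitian form by a linear map cannot increase the number of its positive or of its negative eigenvalues.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:torelli}]
A symplectomorphism $\hat{M}_f \rightarrow \hat{M}_g$ restricts to a symplectic embedding of $M_f$, and also shows that $\mu(f) = \mu(g)$. Now apply Corollary \ref{th:semicontinuity}(i).
\end{proof}

We conclude with two more consequences. In odd complex dimension, the intersection form puts no bound on the number of disjoint Lagrangian spheres. Bounds in the presence of a dilation were found in \cite{seidel-disjoinable}. For the singularities below, one gets the exact number.

\begin{corollary} \label{th:delta}
Let $h$ be an isolated plane curve singularity, and $g = h(x_1,x_2) - y_1^2 - y_2^2$. The maximal number of pairwise disjoint Lagrangian spheres in $\hat{M}_g$ is the delta invariant $\delta(h)$.
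\end{corollary}

\begin{proof}
The curve $h = 0$ has a deformation with $\delta(h)$ nodes. Its double suspension is a deformation of $g$ with as many nodes in a single fibre, and their vanishing cycles are disjoint.

Conversely, a neighbourhood of a Lagrangian sphere is the Milnor fibre of a nondegenerate critical point, for which $\mu_+ = 1$ whenever $\omega \neq 1$. So the number of disjoint spheres is at most $\mu_+(g,e^{i\theta})$ for all small $\theta > 0$. As $\theta \rightarrow 0$, the Tristram-Levine form divided by $\theta$ converges to $i(S_g - S_g^t)$. Up to sign, $S_g - S_g^t$ is the intersection form of the Milnor fibre of $h$. If that surface has genus $\gamma$ and $\beta$ boundary components, the limit has $\gamma$ negative eigenvalues. Hence $\mu_+(g,e^{i\theta}) \leq \mu(h) - \gamma = \gamma + \beta - 1$ for small $\theta$. This is $\delta(h)$, by Milnor's formula $2\delta = \mu + \beta - 1$.
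\end{proof}

\begin{corollary}
For $g$ as in Theorem \ref{th:torelli}, every symplectomorphism of $\hat{M}_g$ preserves the restriction of the Seifert form to the radical of the intersection form.
\end{corollary}

\begin{proof}
By Theorem \ref{th:embedding}, the action on $H_n(M_g)$ is $P(1)$, where $P^*Q_gP = Q_g$. Differentiate this equation at $q = 1$, and evaluate it on two vectors in the radical. Since $P(1)$ preserves the radical, the terms involving the derivative of $P$ drop out. What remains says that $P(1)$ preserves $dQ_g/dq = \eps S_g^t$ on such vectors.
\end{proof}

\end{document}
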